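\documentclass{article}
\usepackage{latexsym,amssymb}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{center}
{\bf On the Connectivity of $p$-Subgroup Complexes}\\
\medskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\noindent {\bf Introduction:} Let $p$ be a prime, and let $\A(G)$ be the poset of non-trivial elementary Abelian $p$-subgroups of a finite group $G.$ We will prove that $\A(G)$ is highly connected whenever the $p$-rank of $G$ is large, unless nearly all of that rank comes from a few groups of Lie type in characteristic $p$ of small Lie rank. More precisely, for each $k$ there is a constant $r=r(p,k)$ such that, if $\A(G)$ is not $k$-connected, then $G$ has normal subgroups $M\leq N$ with the following properties: $M$ is $p$-solvable, both $M$ and $G/N$ have $p$-rank at most $r,$ and $N/M$ is a direct product of at most $r$ simple groups of Lie type in characteristic $p,$ each of Lie rank at most $r.$ For $p$-solvable groups we can be explicit: $p$-rank $p^{24(k+1)}$ forces $k$-connectivity, and $p$-rank $p^{k}$ does not. At the end we show that connectivity cannot be improved to sphericity, even for solvable groups.

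\medskip
The starting point is the theorem of G. Navarro and G. R. Robinson [12] that the simple endo-trivial modules of a $p$-solvable group of $p$-rank at least $2$ are $1$-dimensional. Their proof first excludes strongly $p$-embedded subgroups, which amounts to showing that $\A(G)$ is connected. J. Grodal [9] later showed, for arbitrary $G,$ that the modules whose restriction to a Sylow $p$-subgroup is the sum of a $1$-dimensional and a free module are governed by the low-dimensional homotopy of $\A(G).$ He related [12] to conjectures of D. Quillen and M. Aschbacher on its connectivity.

\medskip
The case $k=0$ of our result follows from the known list of groups with a strongly $p$-embedded subgroup. For $k=1,$ Aschbacher [1] reduced the question to almost simple groups, under a hypothesis on links and assuming a conjecture about coprime actions (see also Segev [16], and Minian and Piterman [11]). Particular families were treated by Das [6] and Ksontini [10], among others. Quillen [14] determined the connectivity for groups of Lie type in characteristic $p,$ for certain general linear groups, and for extensions of solvable $p'$-groups by elementary Abelian $p$-groups. We know of no earlier published result for arbitrary groups when $k\geq 2.$

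\medskip
We use the classification of finite simple groups. We need the list itself, the automorphism groups, and the fact, also used in [12], that a simple group of order prime to $p$ has an outer automorphism group with cyclic Sylow $p$-subgroups ([8], Theorem 7.1.2). Our constants are not optimal. In particular, we do not answer Quillen's Problem 12.3 in [14], which asks for the exact connectivity in Lemma 4 below.

\medskip
All groups and posets are finite unless defined by a presentation, and a poset is identified with its order complex. A space is $(-1)$-connected if it is non-empty, and every space is $(-2)$-connected. The join $X*Y$ of an $a$-connected and a $b$-connected space is $(a+b+2)$-connected. A map is $k$-connected if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k.$ We write $s(G)$ for the largest rank of an elementary Abelian $p$-section of $G.$ This is at least the $p$-rank, and $s(G)\leq s(N)+s(G/N)$ for $N\lhd G.$ The first Lemma collects some standard facts.

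\medskip
\noindent {\bf Lemma 1:} \emph{i) Let a poset $Z$ be built from a subposet $X$ by adjoining one element at a time. Suppose that at each step the elements already present which are comparable with the new one form a $(k-1)$-connected poset. Then the inclusion of $X$ in $Z$ is $k$-connected.\\
ii) Let $f:X\to Y$ be order-preserving, with $f^{-1}(Y_{\leq y})*Y_{>y}$ $(k-1)$-connected for all $y\in Y.$ Then $f$ is $k$-connected. The same holds with the orders reversed.\\
iii) If $O_p(G)\neq 1,$ then $\A(G)$ is contractible.\\
iv) Let an elementary Abelian $p$-group $A$ of rank $n$ act on a solvable $p'$-group $H.$ Then $\A(HA)$ is homotopy equivalent to a wedge of $(n-1)$-spheres, and at least one sphere occurs if the action is faithful.}

\medskip
\noindent {\bf Proof:} In i), each step attaches a cone to a $(k-1)$-connected subcomplex. For ii), order the disjoint union of $X$ and $Y$ by declaring $x<y$ when $f(x)\leq y.$ This poset deformation retracts to $Y.$ Now apply i), adjoining the elements of $Y$ to $X$ in decreasing order. Parts iii) and iv) are 2.4 and 11.2 of [14].

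\medskip
From now on, $k\geq 0$ is fixed. The next Lemma adapts the closed relations of Quillen [14].

\medskip
\noindent {\bf Lemma 2:} \emph{i) Let $E$ be an elementary Abelian $p$-subgroup of $G,$ possibly trivial, let $X=\A(G)_{>E},$ and let $Y$ be a $k$-connected poset. Let $\sim$ be a relation between $X$ and $Y$ which is preserved on passing to smaller elements of either. Suppose that $\{D:D\sim y\}$ is $k$-connected for all $y\in Y,$ and that $\{y:D\sim y\}$ is $k$-connected for all $D\in X$ with $|D:E|\leq p^{k+1}.$ Then $X$ is $k$-connected.\\
ii) Let $G$ act on a poset $\Delta.$ Suppose that the fixed poset $\Delta^{E}$ is $k$-connected for each elementary Abelian $E$ with $1\leq |E|\leq p^{k+1},$ and that $\A(G_c)$ is $k$-connected for the stabilizer $G_c$ of each non-empty chain $c$ in $\Delta.$ Then $\A(G)$ is $k$-connected.}

\medskip
\noindent {\bf Proof:} i) Let $Z=\{(D,y):D\sim y\}.$ The preimage in $Z$ of $Y_{\geq y}$ deformation retracts to $\{D:D\sim y\}.$ By Lemma 1 ii), the projection $Z\to Y$ is $(k+1)$-connected, so $Z$ is $k$-connected. Similarly, the preimage of $X_{\geq D}$ deformation retracts to $\{y:D\sim y\}.$ If $|D:E|=p^{b},$ then $X_{<D}$ is the poset of proper non-zero subspaces of $D/E,$ which is $(b-3)$-connected. The join of these two posets is $(k-1)$-connected, by hypothesis if $b\leq k+1,$ and because of the second factor otherwise. Hence $Z\to X$ is $k$-connected.

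\medskip
\noindent ii) Apply i) with $E=1$ and with $Y$ the poset of non-empty chains in $\Delta,$ where $D\sim c$ means $D\leq G_c.$

\medskip
We now consider coprime actions. Let $A$ be an elementary Abelian $p$-group acting on a $p'$-group $H.$ Each member of $\A(HA)$ is $H$-conjugate to a unique subgroup $B$ of $A.$ Moreover $N_H(B)=C_H(B),$ and $\A(HA)_{>B}$ is isomorphic to $\A(C_H(B)\rtimes A/B).$

\medskip
\noindent {\bf Lemma 3:} \emph{Let $A$ have rank $n\geq 1,$ let $L$ be a $p'$-group, and let $A$ act by translation on the group $H=L^{A}$ of functions from $A$ to $L.$ Then $X=\A(HA)$ is $(n-2)$-connected.}

\medskip
\noindent {\bf Proof:} We use induction on $n,$ and may suppose that $n\geq 2.$ Notice that $C_H(B)=L^{A/B}.$ For $x\in L$ and $S\subseteq A,$ let $x_S\in H$ take the value $x$ on $S$ and $1$ elsewhere. We write $x_v$ when $S=\{v\}.$

\medskip
We first show that $H$ acts trivially on $H_i(X)$ for $i\leq n-2,$ with any coefficients. Let $X'$ consist of the members of $X$ of rank at least $2.$ By induction and Lemma 1 i), the inclusion $X'\to X$ is $(n-2)$-connected, so it is surjective on these homology groups. Fix an element $x_v.$ For $E\in X',$ the conjugates of $x_v$ under $E$ lie in distinct factors of $H,$ so they generate an Abelian $E$-invariant subgroup $J_E.$ The poset $\A(J_EE)$ increases with $E,$ and contains all non-trivial subgroups of $E$ together with their conjugates under $x_v.$ If $E$ has rank $b,$ this poset is $(b-2)$-connected by Lemma 1 iv), while a chain in $X'$ with largest member $E$ has dimension at most $b-2.$ By the carrier lemma ([2], Lemma 10.1), the inclusion $X'\to X$ is homotopic to its composite with conjugation by $x_v.$ The elements $x_v$ generate $H,$ so the claim follows.

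\medskip
Next we show that $\widetilde H^{i}(X;\F)=0$ for $i\leq n-2$ and every algebraically closed field $\F.$ If not, take $i$ minimal. Since $H$ acts trivially on $\widetilde H^{i}(X;\F),$ the hypercohomology of $H$ with coefficients in the augmented cochain complex of $X$ is non-zero in degree $i.$ We compute it with the other spectral sequence. For a covariant functor $\Phi$ on finite sets and surjections, let $K(\Phi)$ be the complex with $\Phi(A)$ in degree $-1,$ with
$$\prod_{1<B_0<\cdots<B_a\leq A}\Phi(A/B_a)$$
in degree $a\geq 0,$ and with the usual differential. By Shapiro's Lemma, the $j$-th row of the spectral sequence is $K(\Phi_j),$ where $\Phi_j(T)=H^{j}(L^{T};\F).$ We obtain a contradiction if $K(\Phi_j)$ is exact for all $j\leq n-1.$ For $j=0,$ it is the augmented cochain complex of the contractible poset $\A(A).$ If $\F$ has characteristic $p,$ the other rows vanish, so suppose that it does not.

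\medskip
Let $t\leq n-1,$ and consider the functor $T\mapsto \F[T^{t}].$ Its value at $A/B$ has a basis indexed by the $t$-tuples of linear characters of $A$ which are trivial on $B.$ Its complex is therefore a direct sum, over all $t$-tuples of characters, of the augmented cochain complexes of the posets $\A(D),$ where $D$ is the common kernel of the tuple. As $D\neq 1,$ this is exact. Let $I_t(T)$ be the quotient of $\F[T^{t}]$ by the span of the tuples with a repeated entry. Filtering that span by the number of distinct entries gives direct sums of the functors $I_u$ with $u<t.$ By induction on $t,$ we see that $K(I_t)$ is exact. It is a bounded complex of free modules for the symmetric group $S_t,$ so it remains exact after tensoring over $\F S_t$ with any module.

\medskip
Now $H^{*}(L^{T};\F)$ is the tensor product of copies of $R=H^{*}(L;\F)$ indexed by $T,$ and a surjection acts by multiplying factors together. Filter it by the number $t$ of factors taken from the part $R^{+}$ of positive degree. The quotients are the functors $I_t\otimes_{\F S_t}(R^{+})^{\otimes t},$ and only those with $t\leq j$ contribute in degree $j.$ Hence $K(\Phi_j)$ is exact for $j\leq n-1.$ It follows that the reduced integral homology of $X$ vanishes in degrees at most $n-2.$

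\medskip
By the Hurewicz Theorem, it remains to prove that $\pi_1(X)$ is Abelian when $n\geq 3.$ Let $\Gamma$ be the colimit of the groups $C_H(B),$ $1<B\leq A,$ under inclusion. Then $\pi_1(X)$ is the kernel of the natural map $\Gamma\to H$ (see [4], Chapter II.12). For $x\in L,$ the same description and Lemma 1 iv) show that $\langle x\rangle^{A}$ is the colimit of its subgroups $\langle x\rangle^{A/B}.$ This gives a homomorphism $\langle x\rangle^{A}\to\Gamma$ extending the canonical maps. Let $\tilde x_S$ be the image of $x_S,$ and let $\Gamma_v=\langle \tilde x_v:x\in L\rangle.$ The subgroups $\Gamma_v$ generate $\Gamma.$

\medskip
We claim that $\tilde x_v$ commutes with $\tilde y_w$ if $v\neq w.$ Write $A$ additively, taking $v=0.$ For a linear form $\lambda$ on $A,$ let $h_\lambda$ be the characteristic function of $\{u:\lambda(u)=1\}.$ Then
$$\sum_{\lambda(w)=1}h_\lambda-\sum_{\lambda(w)=0}h_\lambda$$
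is $p^{n-1}$ times the characteristic function of $\{w\}.$ Hence $\tilde y_w$ is a product of powers of elements $\tilde y_\pi,$ where $\pi$ is an affine hyperplane not containing $v.$ Let $\pi$ be a coset of the subgroup $U,$ and let $J$ be the group of functions in $\langle x\rangle^{A}$ supported on $U.$ As $U$ is not cyclic, $J$ is generated by the subgroups $C_J(B)$ with $1<B\leq U.$ Each of these commutes with $y_\pi$ inside $C_H(B),$ since the supports are disjoint. As $x_v\in J,$ the claim follows.

\medskip
Consequently $\tilde y_v$ acts on $\Gamma_v$ as $\tilde y_A=\prod_w\tilde y_w$ does, and $y\mapsto\tilde y_A$ is a homomorphism on $L.$ So an element of $\Gamma_v$ with trivial image in $H$ centralizes $\Gamma_v,$ and is central in $\Gamma.$ Every element of $\pi_1(X)$ is a product of such elements, so $\pi_1(X)$ is Abelian.

\medskip
\noindent {\bf Lemma 4:} \emph{Let an elementary Abelian $p$-group $A$ of rank $n$ act on any $p'$-group $H.$ Then $\A(HA)$ is $(\lceil n/2\rceil-2)$-connected.}

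\medskip
\noindent {\bf Proof:} We use induction, first on $n$ and then on $|H|.$ We may suppose that $n\geq 3,$ and, by Lemma 1 iii), that $A$ acts faithfully. Suppose that $H$ has an $A$-invariant normal subgroup $N$ with $1<N<H,$ and consider the natural map $f$ from $\A(HA)$ to $Y=\A(HA/N).$ If $y\in Y$ is the image of a subgroup $E$ of rank $b,$ then $f^{-1}(Y_{\leq y})=\A(NE).$ By induction, its join with $Y_{>y}$ is $(\lceil b/2\rceil+\lceil (n-b)/2\rceil-2)$-connected. The result then follows from Lemma 1 ii) and induction applied to $Y.$

\medskip
By Lemma 1 iv), we may now suppose that $H$ is a direct product of non-Abelian simple groups permuted transitively by $A.$ The stabilizer $A_0$ of a factor $L$ acts faithfully on $L,$ as $A$ is Abelian, so it embeds in ${\rm Out}(L).$ Hence $|A_0|\leq p.$ If $A_0=1,$ Lemma 3 applies. Otherwise, a complement $U$ to $A_0$ in $A$ permutes the factors regularly, and $\A(HU)$ is $(n-3)$-connected by Lemma 3. The members $E$ of $\A(HA)$ with $E\cap HU\neq 1$ form a poset which deformation retracts to $\A(HU).$ Every other member has order $p,$ and the poset above it is $(\lceil (n-1)/2\rceil-2)$-connected by induction. Lemma 1 i) completes the proof.

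\medskip
To pass to arbitrary Sylow $p$-subgroups, we need to control the posets $\A(G)_{>E}.$

\medskip
\noindent {\bf Lemma 5:} \emph{Let $Q$ be a normal $p$-subgroup of $G$ with $s(Q)\geq p^{12(k+1)}.$ Then $\A(G)_{>E}$ is $k$-connected for every elementary Abelian $p$-subgroup $E$ of rank at most $2k+2,$ including $E=1.$}

\medskip
\noindent {\bf Proof:} Let $D\geq E$ be elementary Abelian with $|D:E|\leq p^{k+1},$ and set $Y_D=\A(C_{QE}(D))_{>E}.$ We first show that $Y_D$ is $k$-connected.

\medskip
Choose $V$ maximal among the Abelian normal subgroups of $QD$ contained in $Q.$ Then $C_Q(V)=V.$ Let $w$ be the rank of $W=\Omega_1(V).$ A $p$-group of automorphisms of $V$ has sectional rank at most $w(5w-1)/2$ ([15], Lemma 7.44), so $s(Q)\leq 3w^{2}.$ Since $p^{4(k+1)}>12(k+1)^{2},$ we obtain $w>(2k+2)p^{4k+4}.$ For any subgroup $T$ of $QD,$ the rank of $C_W(T)$ is at least $w/|T|.$ Thus $C_W(T)\not\leq E$ whenever $|T|\leq p^{4k+4}.$

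\medskip
Apply Lemma 2 i) to the group $C_{QE}(D)$ and the poset $Y=\A(C_W(D)E)_{>E},$ the relation being that two subgroups commute. The poset $Y$ has a largest member, so it is contractible. For $y\in Y,$ the poset of those $D'\in Y_D$ which commute with $y$ is contracted by $D'\leq D'y\geq y.$ If $D'\in Y_D$ and $|D':E|\leq p^{k+1},$ then $|DD'|\leq p^{4k+4},$ so the members of $Y$ which commute with $D'$ have a largest member $C_W(DD')E.$ Hence $Y_D$ is $k$-connected.

\medskip
Now apply Lemma 2 i) to $G$ and the poset $Y_E,$ with the same relation. The members of $\A(G)_{>E}$ which commute with a given $y$ form a contractible poset as before, and the members of $Y_E$ which commute with $D$ form the poset $Y_D.$

\medskip
\noindent {\bf Corollary 1:} \emph{If $G$ has a normal $p$-solvable subgroup $M$ with $s(M)\geq p^{24(k+1)},$ then $\A(G)$ is $k$-connected.}

\medskip
\noindent {\bf Proof:} Let $N=O_{p'}(M)$ and $Q=O_p(M/N).$ By the Hall--Higman Lemma, $M/O_{p',p}(M)$ acts faithfully on $Q/\Phi(Q).$ A Sylow $p$-subgroup of ${\rm GL}(d,p)$ has order $p^{d(d-1)/2},$ so $s(M)\leq s(Q)^{2}.$ Hence Lemma 5 applies to the normal subgroup $Q$ of $G/N.$ In particular, $Y=\A(G/N)$ is $k$-connected. Let $f:\A(G)\to Y$ be the natural map, and let $y\in Y$ be the image of a subgroup $E$ of rank $b.$ If $b\leq 2k+2,$ then $Y_{>y}$ is $k$-connected by Lemma 5. If $b\geq 2k+3,$ then $f^{-1}(Y_{\leq y})=\A(NE)$ is $k$-connected by Lemma 4. By Lemma 1 ii), $f$ is $(k+1)$-connected.

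\medskip
We will reduce all other cases to this one. Let $M$ be the largest normal $p$-solvable subgroup of $G.$ The socle of $G/M$ is a direct product of non-Abelian simple groups of order divisible by $p,$ on which $G/M$ acts faithfully. We call these simple groups the \emph{$p$-factors} of $G.$

\medskip
\noindent {\bf Lemma 6:} \emph{Let $m=p^{24(k+1)}.$ If $G$ has at least $p^{k+1}(m+k+2)$ $p$-factors, then $\A(G)$ is $k$-connected.}

\medskip
\noindent {\bf Proof:} Let $L_1,\ldots,L_t$ be the $p$-factors. Let $\Delta_1$ be the poset of non-trivial products $Q_1\times\cdots\times Q_t,$ where each $Q_i$ is a $p$-subgroup of $L_i.$ Let $\Delta$ consist of those for which at least $m$ of the $Q_i$ are non-trivial. We verify the hypotheses of Lemma 2 ii) for $\Delta.$

\medskip
If a chain in $\Delta$ has smallest member $Q,$ then the preimage of $Q$ in $G$ is a normal $p$-solvable subgroup of the stabilizer of the chain. It has an elementary Abelian section of rank $m,$ so Corollary 1 applies to that stabilizer.

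\medskip
Let $E$ be a $p$-subgroup of order at most $p^{k+1}.$ It has $u\geq m+k+2$ orbits on the $p$-factors. For a representative $L_i$ of an orbit, the poset of non-trivial $p$-subgroups of $L_i$ invariant under $N_E(L_i)$ is non-empty, since it contains a Sylow $p$-subgroup. The poset $\Delta_1^{E}$ is homotopy equivalent to the join of these $u$ posets ([14], 1.9), so it is $(u-2)$-connected. A member of $\Delta_1^{E}$ outside $\Delta$ is trivial on at least $u-m$ orbits. The poset above it is therefore equivalent to a join with at least $u-m$ non-empty terms, and is $k$-connected. Adjoining these members to $\Delta^{E}$ in decreasing order, we see from Lemma 1 i) that $\Delta^{E}$ is $k$-connected.

\medskip
It remains to deal with a single large $p$-factor. Suppose that $L$ is an alternating group of degree $\rho+1,$ or a simple classical group of Lie rank $\rho$ in any characteristic. We call $\rho$ the \emph{size} of $L,$ and only consider $\rho\geq 6.$ Let $\Delta(L)$ be the complex of flags of proper non-empty subsets of the permuted set in the first case, and the Tits building in the second. We number the types of vertices from $1$ to $\rho$ in the usual way, by cardinality or by dimension. Put
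$$J=\{i:(\rho+1)/3\leq i\leq 2(\rho+1)/3\},$$
and let $\Delta_J(L)$ be the subcomplex of simplices all of whose types lie in $J.$ It is invariant under ${\rm Aut}(L).$ We identify each complex with its poset of non-empty simplices.

\medskip
\noindent {\bf Lemma 7:} \emph{Let $P$ be a group of automorphisms of $\Delta(L),$ induced by permutations if $L$ is alternating. If $\rho$ is large enough in terms of $|P|$ and $k,$ then $\Delta(L)^{P}$ and $\Delta_J(L)^{P}$ are $k$-connected.}

\medskip
\noindent {\bf Proof:} If $L$ is alternating and $P$ has $u\geq \rho/|P|$ orbits, then $\Delta(L)^{P}$ is a sphere of dimension $u-2.$ Suppose that $L$ is classical, with natural module $V$ of dimension $n\geq\rho$ over a field of order $\ell^{f},$ where $\ell$ is prime. We use the symplectic module for odd-dimensional orthogonal groups in characteristic $2.$ Each $g\in P$ is induced by a semilinear similarity $\tilde g$ of $V$ or, in the linear case, by a semilinear bijection $\tilde g$ from $V$ to $V$ or to $V^{*}$ (see [18]). We call $g$ a duality in the last case.

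\medskip
Consider the equations $(v,\tilde gv)=0$ for $g\in P,$ together with the equation saying that $v$ is singular in the orthogonal case. In the linear case, we take only the equations for dualities, using the natural pairing. Over $\F_\ell,$ these are at most $f(|P|+1)$ homogeneous quadratic equations in $fn$ variables. If $n>2|P|+2,$ the Chevalley--Warning Theorem gives a solution $v\neq 0.$ Let $W$ be the span of the vectors $\tilde gv,$ where $g$ is not a duality. If $V$ carries a form, $W$ is totally singular and $P$-invariant, and we put $W'=W^{\perp}.$ In the linear case without dualities, $W$ is $P$-invariant and we put $W'=V.$ If there are dualities, they interchange $W$ with a subspace $W'\geq W.$ In each case $P$ stabilizes a non-empty simplex and acts in the same manner on $W'/W,$ which has dimension at least $n-2|P|.$ For large $\rho$ we can repeat this step $k+2$ times. So the set $Y$ of points of the building fixed by $P$ has dimension $d\geq k+1.$

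\medskip
We now use the geodesic form of the Solomon--Tits argument (compare Serre [17]). Choose $x\in Y$ interior to a simplex $\sigma$ whose fixed part has dimension $d.$ An antipode of $x$ in $Y$ is interior to a $P$-stable simplex opposite to $\sigma.$ The fixed part of that simplex also has dimension $d,$ since opposition commutes with the action of $P$ on types. Every other point of $Y$ is joined to $x$ by a unique shortest path, which lies in $Y.$ Hence, up to homotopy, $Y$ is obtained from a contractible space by attaching $d$-cells. Thus $\Delta(L)^{P}$ is $k$-connected.

\medskip
Finally, consider the $P$-stable simplices having at least one type in $J.$ They form a poset which deformation retracts to $\Delta_J(L)^{P},$ by discarding the vertices of other types. Let $\tau$ be a $P$-stable simplex with no type in $J.$ As $J$ is connected in the diagram, the link of $\tau$ is a join with a $P$-stable factor containing all the types in $J.$ This factor is a complex of the same kind, of size at least $|J|.$ By what we have proved, its fixed poset is $k$-connected for large $\rho,$ and so the poset of $P$-stable simplices above $\tau$ is $k$-connected. Adjoining these $\tau$ in decreasing order, we see that the inclusion of $\Delta_J(L)^{P}$ in $\Delta(L)^{P}$ is $(k+1)$-connected.

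\medskip
The reason for choosing $J$ in the middle of the diagram is that every simplex stabilizer then has two large $p$-factors in place of one.

\medskip
\noindent {\bf Lemma 8:} \emph{There is a number $\rho_1,$ depending only on $p$ and $k,$ such that $\A(G)$ is $k$-connected whenever $G$ has an alternating or classical $p$-factor of size at least $\rho_1.$}

\medskip
\noindent {\bf Proof:} We prove, by descending induction on $j,$ that there is a number $\rho_j$ such that $\A(G)$ is $k$-connected whenever $G$ has at least $j$ such $p$-factors of size at least $\rho_j.$ Lemma 6 gives this for large $j.$ Given $\rho_{j+1},$ choose $\rho_j$ so large that Lemma 7 applies to all groups $P$ of order at most $p^{k+1},$ and that $(\rho_j-2)/3\geq\max(\rho_{j+1},p,6).$

\medskip
Let $L_1,\ldots,L_t$ be all the alternating or classical $p$-factors of $G$ of size at least $\rho_j,$ and suppose that $t\geq j.$ Then $G$ acts on the join $\Delta$ of the complexes $\Delta_J(L_i).$ Let $E$ be a subgroup of order at most $p^{k+1}.$ The fixed poset $\Delta^{E}$ is equivalent to the join of the fixed posets of $N_E(L_i)$ on $\Delta_J(L_i),$ taken over representatives of the $E$-orbits. By Lemma 7, it is $k$-connected.

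\medskip
Let $c$ be a chain of simplices of $\Delta,$ with largest member $\sigma.$ Let $S_i$ be the stabilizer in $L_i$ of the part of $\sigma$ lying in $\Delta_J(L_i).$ The preimage in $G$ of $S_1\times\cdots\times S_t$ is a normal subgroup of $G_c.$ If the $i$-th part of $\sigma$ is empty, then $S_i=L_i.$ Otherwise, $S_i$ is a parabolic subgroup or the stabilizer of a flag of subsets. The two ends of the diagram then give two distinct simple normal subgroups of $S_i$ modulo its solvable radical. They are alternating or classical of size at least $(\rho_j-2)/3,$ and so have order divisible by $p.$ Since $\sigma$ is non-empty, $G_c$ has at least $t+1$ alternating or classical $p$-factors of size at least $\rho_{j+1}.$ Thus $\A(G_c)$ is $k$-connected by induction, and Lemma 2 ii) applies.

\medskip
\noindent {\bf Theorem:} \emph{For each prime $p$ and each $k\geq 0,$ there is a number $r=r(p,k)$ with the following property. If $G$ is a finite group for which $\A(G)$ is not $k$-connected, then $G$ has normal subgroups $M\leq N$ such that:\\
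i) $M$ is $p$-solvable and $s(M)\leq r.$\\
ii) $N/M$ is a direct product of at most $r$ simple groups of Lie type in characteristic $p,$ each of Lie rank at most $r.$ The product may be empty.\\
iii) $s(G/N)\leq r.$\\
In particular, if $G$ has $p$-rank greater than $2r$ and no composition factor of Lie type in characteristic $p,$ then $\A(G)$ is $k$-connected.}

\medskip
\noindent {\bf Proof:} Let $M$ be the largest normal $p$-solvable subgroup of $G,$ and let $L_1,\ldots,L_t$ be the $p$-factors. Let $N/M$ be the product of those of Lie type in characteristic $p.$ Throughout, ``bounded'' means bounded in terms of $p$ and $k.$ Corollary 1 bounds $s(M),$ Lemma 6 bounds $t,$ and Lemma 8 bounds the sizes of the alternating and classical $L_i.$ The exceptional groups have Lie rank at most $8,$ so i) and ii) hold.

\medskip
By the classification, each $L_i$ outside $N/M$ either has bounded order or is of Lie type of bounded rank in some characteristic $\ell\neq p.$ In the second case it is a section of a finite subgroup of ${\rm GL}(n,\overline{\F}_\ell)$ with $n$ bounded. Finite $p$-subgroups of this group are monomial, so $s(L_i)\leq 2n.$ Also $s({\rm Out}(L_i))\leq 5$ for every $i$ (see [8], Theorem 2.5.12, for the groups of Lie type). The quotient of $G/M$ by its socle has a normal subgroup embedded in $\prod_i{\rm Out}(L_i),$ with quotient embedded in the symmetric group $S_t.$ Hence $s(G/N)$ is bounded.

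\medskip
We may take $r\geq p^{24(k+1)}.$ The Theorem then has the following consequence for representations.

\medskip
\noindent {\bf Corollary 2:} \emph{Suppose that $G$ has no normal subgroups $M\leq N$ satisfying i)--iii).\\
a) For every $\mathbb{Z}G$-module $V$ and every $i\leq k,$ the natural map from $H^{i}(G;V)$ to the equivariant cohomology $H^{i}_G(\A(G);V)$ is an isomorphism.\\
b) If $k\geq 1$ and $\F$ is algebraically closed of characteristic $p,$ then every indecomposable endo-trivial $\F G$-module is a Heller translate of a $1$-dimensional module.}

\medskip
\noindent {\bf Proof:} The map from the Borel construction of $\A(G)$ to $BG$ has fibre $\A(G),$ so it is $(k+1)$-connected. This gives a). For b), notice that $s(G)>r,$ for otherwise we could take $M=N=1.$ By Lemma 5, a Sylow $p$-subgroup $P$ of $G$ has no maximal elementary Abelian subgroup of rank at most $2.$ Its group of endo-trivial modules is therefore generated by the first Heller translate of $\F$ (see [5]). So some Heller translate of the given module restricts to $P$ as the sum of $\F$ and a free module. As $\A(G)$ is simply connected, Theorem C of [9] shows that this translate is $1$-dimensional.

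\medskip
\noindent {\bf Remark:} The factor $N/M$ cannot be omitted from the Theorem. For a group of Lie type in characteristic $p,$ the poset $\A(G)$ is homotopy equivalent to the building ([14], 3.1), whose connectivity does not grow with the field.

\medskip
The exponential growth in Corollary 1 is also necessary. Let $P$ be a non-trivial $p$-group, and let $H$ be the additive group of $\F_qP$ for a prime $q\neq p.$ The wedge decomposition of Pulkus and Welker ([13], Theorem 1.1) shows that $\A(HE)*\A(P)_{>E}$ is, up to homotopy, a wedge summand of $\A(HP)$ for each $E\in\A(P).$ Take for $P$ the regular wreath product of a group of order $p$ by an elementary Abelian group $T$ of rank $k.$ Then $P$ has $p$-rank at least $p^{k},$ while $E=C_P(T)$ is a maximal elementary Abelian subgroup of rank $k+1.$ By Lemma 1 iv), $\A(HP)$ has non-zero reduced homology in degree $k.$

\medskip
One might hope that $\A(G)$ is always a wedge of spheres, at least for solvable $G.$ This question is attributed to J. Th\'evenaz in [13]. It has a negative answer for arbitrary groups by an example of J. Shareshian (see [11]). A positive answer for solvable groups and odd $p$ was stated by Fumagalli [7], but Bornand [3] found a gap in the proof and left the question open. The answer is negative for every prime.

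\medskip
\noindent {\bf Proposition:} \emph{For every non-empty finite simplicial complex $K,$ there is a solvable group $G$ such that some suspension of $K$ is a homotopy retract of $\A(G).$ In particular, the homology of $\A(G)$ can have torsion of any order.}

\medskip
\noindent {\bf Proof:} After subdividing, we may suppose that $K$ is a flag complex on $\{1,\ldots,m\}$ which is not a simplex (a point may be replaced by a subdivided edge). Let $Z$ be the $\F_p$-space with a basis $e_{ij}$ indexed by the non-adjacent pairs $i<j,$ and let $d=\dim Z.$ Make $P=\F_p^{m}\times Z$ into a group by
$$(v,z)(v',z')=\Big(v+v',\;z+z'+\sum v_iv'_je_{ij}\Big).$$
Two elements commute exactly when $v_iv'_j=v_jv'_i$ for all non-adjacent $i$ and $j.$ For a simplex $\sigma$ of $K,$ the elements $(v,z)$ with $v$ supported on $\sigma$ form a member $g(\sigma)$ of $Y=\A(P)_{>Z}.$

\medskip
Given $E\in Y,$ form the graph whose vertices are the coordinates not vanishing identically on $E/Z,$ two being joined if they are non-adjacent in $K.$ Coordinates in the same component are proportional on $E/Z.$ So the components belonging to a smaller member of $Y$ are among those belonging to $E.$ The least vertices of the components form a simplex $h(E)$ of $K.$ The maps $g$ and $h$ preserve order, and $hg$ is the identity, so $K$ is a retract of $Y.$ Let $G=HP,$ with $H$ as in the Remark. Then $\A(HZ)$ is a non-empty wedge of $(d-1)$-spheres, and $\A(HZ)*Y$ is a wedge summand of $\A(G).$ Hence the $d$-fold suspension of $K$ is a homotopy retract of $\A(G).$

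\medskip
\begin{center}
{\bf REFERENCES}
\end{center}

\medskip
\noindent [1] M. Aschbacher, \emph{Simple connectivity of $p$-group complexes}, Israel J. Math. 82 (1993), 1--43.

\medskip
\noindent [2] A. Bj\"orner, \emph{Topological methods}, in Handbook of Combinatorics, Elsevier, Amsterdam, 1995.

\medskip
\noindent [3] D. Bornand, \emph{Counterexamples to a fiber theorem}, arXiv preprint.

\medskip
\noindent [4] M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\medskip
\noindent [5] J. F. Carlson and J. Th\'evenaz, \emph{The classification of endo-trivial modules}, Invent. Math. 158 (2004), 389--411.

\medskip
\noindent [6] K. M. Das, \emph{Simple connectivity of the Quillen complex of ${\rm GL}_n(q)$}, J. Algebra 178 (1995), 239--263.

\medskip
\noindent [7] F. Fumagalli, \emph{On the homotopy type of the Quillen complex of solvable groups}, J. Algebra 283 (2005), 639--654.

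\medskip
\noindent [8] D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, AMS, Providence, 1998.

\medskip
\noindent [9] J. Grodal, \emph{Endotrivial modules for finite groups via homotopy theory}, J. Amer. Math. Soc. 36 (2023), 177--250.

\medskip
\noindent [10] R. Ksontini, \emph{Simple connectivity of the Quillen complex of the symmetric group}, J. Combin. Theory Ser. A 103 (2003), 257--279.

\medskip
\noindent [11] E. G. Minian and K. I. Piterman, \emph{The fundamental group of the $p$-subgroup complex}, arXiv:1903.03549.

\medskip
\noindent [12] G. Navarro and G. R. Robinson, \emph{On endo-trivial modules for $p$-solvable groups}, Math. Z. 270 (2012), 983--987.

\medskip
\noindent [13] J. Pulkus and V. Welker, \emph{On the homotopy type of the $p$-subgroup complex for finite solvable groups}, J. Austral. Math. Soc. Ser. A 69 (2000), 212--228.

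\medskip
\noindent [14] D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978), 101--128.

\medskip
\noindent [15] D. J. S. Robinson, \emph{Finiteness conditions and generalized soluble groups, Part 2}, Springer, Berlin, 1972.

\medskip
\noindent [16] Y. Segev, \emph{Simply connected coset complexes for rank $1$ groups of Lie type}, Math. Z. 217 (1994), 199--214.

\medskip
\noindent [17] J.-P. Serre, \emph{Compl\`ete r\'eductibilit\'e}, S\'eminaire Bourbaki, Expos\'e 932, Ast\'erisque 299 (2005), 195--217.

\medskip
\noindent [18] J. Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Mathematics 386, Springer, Berlin, 1974.

\end{document}
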